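\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cut}{\mathfrak{c}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[3D ZK resolution at large speeds]{Soliton resolution at large speeds for the 3D quadratic Zakharov-Kuznetsov equation}
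\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
$$\partial_t u+\partial_x\Delta u+\partial_x u^2=0$$
on $\R^3$ for $H^1$ data of any size and without symmetry. We prove that, as $t\to+\infty$, the solution converges in $H^1$ to a finite sum of solitary waves in the region $x>\beta t-\tan\theta\sqrt{y^2+z^2}$, for $0\le\theta<\frac\pi3$ and every $\beta$ above a critical speed. This speed is at most $\frac49$ of that of a solitary wave carrying all the mass left over from the solitary waves and the linear radiation. In particular, every solution whose energy is below $\frac49$ of the (negative) ground state energy of the same mass converges to one solitary wave in such a region. No numerical input is used. We do not prove that the critical speed always vanishes.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the long time behavior of real-valued solutions of
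$$
\text{(3D ZK)}\qquad\qquad \partial_t u+\partial_x\Delta u+\partial_x u^2=0,\qquad\qquad
$$
where $t\in\R$ and $\bx=(x,\by)=(x,y,z)\in\R^3$. Zakharov \& Kuznetsov \cite{ZK} introduced this model for ion-acoustic waves in a magnetized plasma, and Lannes, Linares \& Saut \cite{LLS} justified it as a limit of the Euler-Poisson system. The flow preserves
$$
M(u)=\int u^2\,d\bx,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac13u^3\Big)\,d\bx .
$$

Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^2=0$, and set $Q_c(\bx)=cQ(\sqrt c\,\bx)$ and $\bi=(1,0,0)$. For $c>0$, the solitary wave $Q_c(\bx-ct\bi)$ solves the 3D ZK, and
$$
M(Q_c)=\sqrt c\,M(Q),\qquad E(Q_c)=-\frac c6M(Q_c).
$$
Thus the solitary wave of mass $M$ has speed
$$
\bar c(M)=(M/M(Q))^2 .
$$
Its energy $-\frac16\bar c(M)M$ is the least possible at that mass.

These waves are orbitally stable by the work of de Bouard \cite{deB}. Asymptotic stability is due to C\^ote, Mu\~noz, Pilod \& Simpson \cite{CMPS} in two dimensions and to Farah, Holmer, Roudenko \& Yang \cite{FHRY} in three. Both proofs follow the rigidity scheme of Martel \& Merle \cite{MM}, and both rely on a numerically verified spectral property; see also \cite{HR}. Pilod \& Valet treated sums of decoupled solitary waves \cite{PV1} and the collision of two nearly equal ones \cite{PV2}. All these results concern solutions near a sum of solitary waves.

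Large $H^1$ data give global solutions, by Herr \& Kinoshita \cite{HK}. For such solutions, M\'endez, Mu\~noz, Poblete \& Pozo \cite{MMPP} obtained local decay near the origin along a sequence of times, and Segata \cite{Seg} constructed large solutions that scatter. The computations of Klein, Roudenko \& Stoilov \cite{KRS} support the soliton resolution conjecture: a general solution should split into solitary waves and radiation, the latter filling a cone about the negative $x$-axis. We prove this for the fast part of an arbitrary solution.

\begin{theorem}[main theorem]\label{T:main}
Let $u$ be the solution of the 3D ZK with initial condition $u_0\in H^1(\R^3)$. There exist $\beta_*\ge0$, speeds $c_1\ge c_2\ge\dots>\beta_*$ (possibly none, possibly infinitely many), and $C^1$ trajectories $\ba_j(t)$, each defined for large $t$, such that the following holds as $t\to+\infty$.
\begin{enumerate}
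\item (convergence of trajectories) $\ba_j'(t)\to c_j\bi$, and $|\ba_i(t)-\ba_j(t)|\to\infty$ for $i\ne j$.
\item ($H^1$ convergence outside a cone) For all $\beta>\beta_*$ and $0\le\theta<\frac\pi3$,
$$
\Big\|u(t)-\sum_{c_j\ge\beta}Q_{c_j}(\cdot-\ba_j(t))\Big\|_{H^1(x>\beta t-\tan\theta\,|\by|)}\to0 .
$$
\item (size of the critical speed) $e^{t\partial_x\Delta}u(t)$ has a weak limit $u_+$ in $H^1$, the number $M_\infty=M(u_0)-M(u_+)-\sum_jM(Q_{c_j})$ is nonnegative, and
$$
\beta_*\le\tfrac49\,\bar c(M_\infty).
$$
If $u_0$ is invariant under the rotation by $2\pi/k$ about the $x$-axis, then $\beta_*\le\frac4{9k^2}\bar c(M_\infty)$.
\item (negative energy produces solitary waves) For all $c>\beta_*$,
$$
\sum_j(c_j-c)_+M(Q_{c_j})\ge-6E(u_0)-cM(u_0).
$$
\end{enumerate}
\end{theorem}

Equal speeds are allowed. One consequence is an asymptotic stability theorem in which the hypothesis involves only the conserved quantities.

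\begin{corollary}[asymptotic stability in the large]\label{C:large}
Let $M=M(u_0)$, $E=E(u_0)$ and $\bar c=\bar c(M)$, and suppose that
$$E<\tfrac49\big(-\tfrac16\bar cM\big).$$
Then there are $c\in[-6E/M,\bar c]$ and $\ba(t)$, with $\ba'(t)\to c\bi$, such that
$$
\|u(t)-Q_c(\cdot-\ba(t))\|_{H^1(x>\beta t-\tan\theta\,|\by|)}\to0
$$
for all $\beta>(\sqrt{\bar c}-\sqrt c)^2$ and $0\le\theta<\frac\pi3$.
\end{corollary}

Here $(\sqrt{\bar c}-\sqrt c)^2<c/4$, so the region contains the solitary wave. The corollary applies, for instance, to $u_0=sQ$ with $0.8\le s\le1.7$. If $\|u_0-Q\|_{H^1}\le\alpha\ll1$, it gives the convergence statement of \cite{FHRY}, now in $H^1$, for $\beta\gtrsim\alpha^2$, and without numerics.

Theorem \ref{T:main} falls short of the full conjecture in two respects. It gives no description of the nonlinear remainder inside the cone. Moreover, we cannot show that $\beta_*=0$ in general, and without symmetry items (3) and (4) only guarantee a solitary wave under the energy condition of Corollary \ref{C:large}. The proof does identify the obstruction. If $\beta_*>0$, then $u$ has a weak limit of negative energy which does not disperse, does not move to the right, and wanders without bound in $\by$. No such solution is known. We are unable to exclude it because a moving center spoils the transverse virial identity of \S\ref{S:speed}. A term of the same kind appears for the Zakharov system in \cite{CN}.

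The argument has three parts. The first is a Liouville theorem with no smallness assumption. We continue the Fourier-Laplace transform of a solution analytically along the complex characteristic variety, an idea taken from the work of Kuchment \& Vainberg \cite{KV} on embedded eigenvalues, and we improve decay rates step by step, in the spirit of \cite{FH,HS}. The sign of $u^2$ controls the singularities that remain; it was used for a different purpose in \cite{MP,MMPP}. The second part shows that the flux of $6E+cM$ across a plane moving at speed $c$ is nonpositive on average, even when the plane runs through large waves. For this we use invariant measures modulo translations, in a setting related to \cite{MV}. The third part upgrades the averaged statement to the exact monotonicity of \cite{MM,MMT,CMPS,FHRY} by an extremal choice of the plane. The outcome is analogous to the existence of asymptotic velocities in $N$-body scattering \cite{Der}. The weak limit $u_+$ is obtained as in Tao \cite{Tao}.

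\section{Outline of the paper}\label{S:outline}

With $H=\Delta u+u^2$, the densities and fluxes of mass and energy are
\begin{align*}
m&=u^2, & \bj&=-2u_x\nabla u+(\tfrac43u^3-|\nabla u|^2)\,\bi,\\
e&=\tfrac12|\nabla u|^2-\tfrac13u^3, & \bk&=-H\nabla u_x-\tfrac12H^2\,\bi .
\end{align*}
We put $F_c=6E+cM$, so that $F_c(Q_v)=(c-v)M(Q_v)$.

\begin{definition}[limit profiles and critical speed]\label{D:stalled}
A solution $U$ is a \emph{limit profile} of $u$ if $u(t_n,\cdot+\bx_n)\rightharpoonup U(0)$ in $H^1$ for some $t_n\to+\infty$ and $\bx_n\in\R^3$.

A solution $U\ne0$ is \emph{tight} if for each $\epsilon>0$ there is a compact $K\subset H^1$ such that $U(t)$ is a translate of an element of $K$ for all $t>0$ outside a set of upper density at most $\epsilon$. It is \emph{confined} if translations in $x$ suffice. It is \emph{stalled} if it is tight and
$$\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int j_1[U]\,d\bx\,dt\le0 .$$
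The \emph{critical speed} $\beta_*$ of $u$ is the supremum of $0$ and of the numbers $-6E(U)/M(U)$, where $U$ is a stalled limit profile of $u$.
\end{definition}

\begin{lemma}[energy of stalled solutions]\label{L:stalled}
If $U$ is stalled, then $-6E(U)\le\frac49\bar c(M(U))M(U)$. If it is also confined, then $E(U)\ge0$.
\end{lemma}

This is proved in \S\ref{S:speed}, independently of the other results. In particular, $\beta_*<\infty$.

We call $\bn=(1,\boldsymbol\omega)$ \emph{admissible} if $|\boldsymbol\omega|<\sqrt3$. This is the condition for the form
$$q_\bn(\bxi)=|\bxi|^2+2\xi_1\,\bn\cdot\bxi$$
to be positive definite. The radiation cone is $\mathcal C=\{\bv: v_1\le-\sqrt3|(v_2,v_3)|\}$. Thus $\bv\notin\mathcal C$ exactly when $\bn\cdot\bv>0$ for some admissible $\bn$.

\begin{proposition}[Liouville theorem]\label{P:Liouville}
Let $U\ne0$ be a solution and $\bv\notin\mathcal C$. Suppose that for every $\epsilon>0$,
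\begin{equation}\label{E:trapped}
\int_{|\bx-t\bv|>\epsilon|t|}U^2(t)\,d\bx\to0\quad\text{as }t\to\pm\infty .
\end{equation}
Then $\bv=c\bi$ with $c>0$, and $U=Q_c(\bx-ct\bi-\bx_0)$ for some $\bx_0$.
\end{proposition}

For an admissible $\bn$, we write $X=\bn\cdot\bx$ and
\begin{equation}\label{E:G}
G=\bn\cdot(6\bk+c\bj)-\sigma(6e+cm)+\bw\cdot(\bj-cm\,\bi).
\end{equation}
When $\bw=0$, this is the flux of $F_c$ across a plane $X=b+\sigma t$.

\begin{proposition}[averaged flux estimate]\label{P:flux}
Fix $u$, an admissible $\bn$ and $c>\beta_*$. There are $\epsilon_0,C>0$ with the following property. Let $T_n\to\infty$, and let $I_n$ be intervals with $|I_n|\le T_n$ and $\inf I_n\to+\infty$. Let $\chi_n,\sigma_n,\bw_n$ be functions on $I_n\times\R^3$ with Lipschitz constants $O(1/T_n)$, such that $|\chi_n|\le1$, $\chi_n$ is supported in a slab $|X-b_n|\lesssim T_n$, and $|\sigma_n-c|+|\bw_n|\le\epsilon\le\epsilon_0$. Then, with $\sigma=\sigma_n$ and $\bw=\bw_n$ in \eqref{E:G},
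$$
\limsup_{n\to\infty}\frac1{T_n}\int_{I_n}\!\int\chi_n^2\,G[u]\,d\bx\,dt\le C\epsilon^2 .
$$
\end{proposition}

This is deduced from Proposition \ref{P:Liouville} in \S\ref{S:flux}. In \S\ref{S:mon} it is converted into a persistence lemma. Items (1), (2) and (4) of Theorem \ref{T:main} follow in \S\ref{S:resolution}. Item (3) and Corollary \ref{C:large} are proved in \S\ref{S:speed}.

\subsection{Outline of proof of Proposition \ref{P:Liouville}}
Let $W(t,\bx)=U(t,\bx+t\bv)$. A function of $t$ is called \emph{subexponential} if it is $O_\epsilon(e^{\epsilon|t|})$ for every $\epsilon>0$.

\begin{lemma}[exponential decay]\label{L:decay}
We have $\bv=c\bi$ with $c>0$. After rescaling to $c=1$, the norms $\|e^{\mu\cdot\bx}W(t)\|_{H^s}$ are subexponential for all $s$ and all $\mu\in\R^3$ with $|\mu|<\sqrt3/2$. They are bounded if $\|e^{\gamma|\bx|}W(t)\|_{L^2}$ is bounded for some $\gamma>0$.
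\end{lemma}

This is proved in \S\ref{S:decay}. The next two lemmas rest on a result in two complex variables, Lemma \ref{L:cont} in \S\ref{S:cont}.

\begin{lemma}[uniform decay]\label{L:uniform}
For some $\gamma>0$, $\|e^{\gamma|\bx|}W(t)\|_{L^2}$ is bounded on $\R$.
\end{lemma}

\begin{lemma}[stationarity]\label{L:stationary}
$\partial_tW=0$.
\end{lemma}

These are proved in \S\ref{S:uniform} and \S\ref{S:stationary}. They give $W=(1-\Delta)^{-1}W^2>0$. A positive $H^1$ solution of this equation is a translate of $Q$ \cite{GNN,Kw}, and Proposition \ref{P:Liouville} follows.

\subsection{Notational conventions}
Implicit constants may depend on $\sup_t\|u(t)\|_{H^1}$, on $\bn$ and on $c$. The letter $\kappa$ denotes small positive constants. A \emph{cube} is a cube of the unit lattice. For a complex vector, $\zeta^2=\sum\zeta_l^2$.

\section{Review of local theory and local conservation laws}\label{S:local}

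Herr \& Kinoshita \cite{HK} prove that for $s>-\frac12$ there are $b>\frac12$ and $b'>b-1$ with
$$\|\partial_x(uv)\|_{X^{s,b'}}\lesssim\|u\|_{X^{s,b}}\|v\|_{X^{s,b}} .$$
With $s=1$, this gives existence, uniqueness and Lipschitz dependence in $X_T^{1,b}\subset C_TH^1$, where $T$ depends only on $\|u_0\|_{H^1}$. Smooth data give smooth solutions \cite{MoP}. Hence $M$ and $E$ are conserved, and $u$ is global and bounded in $H^1$.

The flow is also weakly continuous. If $u_n(0)\rightharpoonup U(0)$ in $H^1$, then $u_n$ is bounded in $X^{1,b}_T$ and precompact in $C_TL^2_{\rm loc}$, and every limit point equals $U$ by uniqueness. Thus $u_n\to U$ in $C_TL^2_{\rm loc}$ for all $T$, and $u_n(t)\rightharpoonup U(t)$.

For a weight $\phi(\bx)$ which is bounded together with its derivatives,
\begin{align}
\partial_t\int\phi\,m&=\int\nabla\phi\cdot\bj+\int\Delta\phi_x\,m,\label{E:mass}\\
\partial_t\int\phi\,e&=\int\nabla\phi\cdot\bk-\int H\,\nabla\phi_x\cdot\nabla u .\label{E:energy}
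\end{align}
The first identity extends to $H^1$ solutions by approximation. Its linear version is the Kato smoothing estimate, which gives $X^{1,b}_T\subset L^2_TH^2(|X|\le R)$. So \eqref{E:energy} extends as well, when $\nabla\phi$ is supported in such a slab.

\begin{lemma}[local coercivity]\label{L:coercive}
Let $c$ and the function $\sigma$ take values in a compact subset of $(0,\infty)$, and let $|\bw|$ be small. Let $\chi$ have support $S$, and put $\delta=\|\nabla\chi\|_{W^{1,\infty}}$ and $\varrho=\sup_B\|u\|_{L^2(B\cap S)}^{1/2}$, where $B$ ranges over cubes. Then
$$
\int\chi^2G[u]\le-\kappa\|\chi u\|_{H^2}^2+C\varrho\|\chi u\|_{H^1}^2+C\delta^2\|u\|_{H^1(S)}^2 .
$$
The same holds for $\bn\cdot\bj-\sigma m$, with $H^1$ in place of $H^2$.
\end{lemma}

\begin{proof}
For $\bw=0$ and constant $\sigma$, the quadratic part of $\int G$ has symbol $-(3|\bxi|^2+c)(q_\bn(\bxi)+\sigma)$. A variable $\sigma$ can be replaced in that part by its infimum. Commuting $\chi$ with derivatives produces errors of size $\delta\|u\|_{H^1(S)}$ in $L^2$. The remaining terms are bounded by a small multiple of $\|\chi\nabla^2u\|_{L^2}^2$ plus $C\int\chi^2(|u|^3+u^4)$. H\"older's and Sobolev's inequalities on each cube bound the last integral by $C\varrho\|\chi u\|_{H^1}^2$. The terms in $\bw$ are absorbed. The second statement is proved in the same way.
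\end{proof}

Fix a smooth $\chi_0$, positive on $(-1,1)$ and zero elsewhere, with $\int\chi_0^2=1$, and let $\Theta(s)=\int_{-\infty}^s\chi_0^2$. A \emph{cut} is a triple $\cut=(t,b,L)$ with $L\ge1$. Its \emph{zone} is the slab $|X-b|\le L$. We write $M(\cut)$, $E(\cut)$ and $F_c(\cut)$ for the integrals of $m$, $e$ and $6e+cm$ against $\Theta(\frac{X-b}L)$ at time $t$. Along a moving cut,
\begin{equation}\label{E:cut}
\partial_tF_c(t,b(t),L(t))=\frac1L\int\chi^2G[u]+O\big(L^{-2}\|\chi u\|_{H^2}+L^{-3}\big),
\end{equation}
where $\chi=\chi_0(\frac{X-b}L)$, $\sigma=b'+L'\frac{X-b}L$ and $\bw=0$. For a fixed cut, \eqref{E:cut} and Lemma \ref{L:coercive} give
\begin{equation}\label{E:smoothing}
\int_I\|u(t)\|_{H^2(|X-b|\le L)}^2\,dt\lesssim L+|I| .
\end{equation}

\section{$W$ has exponential decay in space}\label{S:decay}

In this section, we prove Lemma \ref{L:decay}.

\emph{Step 1: some exponential decay.} Let $\bn$ be admissible with $\sigma_0=\bn\cdot\bv>0$. For $\eta>0$, let $\ell(t)\in[-\infty,\infty)$ be the maximum of $X$ over the cubes $B$ with $\|W(t)\|_{L^2(B)}\ge\eta$. By \eqref{E:trapped}, $\ell(t)\le C_\epsilon+\epsilon|t|$ for every $\epsilon>0$. If $\psi>0$ and $|\nabla\psi|\lesssim\psi$, then summing over cubes gives
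\begin{equation}\label{E:cubic}
\int\psi|W|^3\lesssim\eta\int\psi(|\nabla W|^2+W^2)+\sup_{X\le\ell(t)}\psi .
\end{equation}
Let $\phi(s)=(1+e^{-\gamma s})^{-1}$, and for $t\le t_0$ let
$$I(t)=\int\phi\big(X-b-\tfrac12\sigma_0(t_0-t)\big)W^2(t) .$$
We have $|\phi'''|\le\gamma^2\phi'$. So for small $\gamma$ and $\eta$, \eqref{E:mass} and \eqref{E:cubic} yield $I'(t)\lesssim e^{\gamma(\ell(t)-b)-\kappa(t_0-t)}$. By \eqref{E:trapped}, $I(t)\to0$ as $t\to-\infty$. We integrate, multiply by $e^{\gamma b}$ and let $b\to\infty$, to obtain
\begin{equation}\label{E:tail}
\int e^{\gamma X}W^2(t_0)\lesssim\int_0^\infty e^{\gamma\ell(t_0-s)-\kappa s}\,ds .
\end{equation}
The right side is subexponential. The same applies to $W(-t,-\bx)$, and to three linearly independent choices of $\bn$. Hence $\|e^{\gamma|\bx|}W\|_{L^2}$ is subexponential for some $\gamma>0$.

\emph{Step 2: the velocity.} For $\zeta\in\mathbb C^3$ with small real part, put
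$$
g(t,\zeta)=\int e^{\zeta\cdot\bx}W\,d\bx,\qquad f(t,\zeta)=\int e^{\zeta\cdot\bx}W^2\,d\bx,\qquad P=\zeta_1\zeta^2-\bv\cdot\zeta .
$$
Then $\partial_tg=Pg+\zeta_1f$. Since $g$ and $f$ are subexponential,
\begin{equation}\label{E:g}
g(t,\zeta)=\mp\zeta_1\int_0^\infty e^{\mp sP}f(t\pm s,\zeta)\,ds\qquad\text{when }\pm\Re P>0 .
\end{equation}
If $\bv$ is not parallel to $\bi$, choose a unit vector $\be\perp\bv$ with $e_1>0$. For $\zeta=\lambda\be$ with $\lambda>0$, we have $P=\lambda^3e_1$ and $f\ge0$. By \eqref{E:trapped}, $f(s,\lambda\be)\ge\frac12M(U)e^{-\lambda\epsilon s}$ for $s\ge s_\epsilon$. Thus $\liminf_{\lambda\to0}|g(0,\lambda\be)|\gtrsim1/\epsilon$ for every $\epsilon$. This is impossible, as $W(0)\in L^1$. So $\bv=c\bi$, and $c>0$ because $\bv\notin\mathcal C$. From now on $c=1$, and $P=\zeta_1(\zeta^2-1)$.

\emph{Step 3: better decay and smoothness.} Let $\Gamma$ be the set of $\mu\in\R^3$ with $|\mu|<1$ and $|(\mu_2,\mu_3)|<\sqrt3|\mu_1|$. For $\mu\in\Gamma$ and $\bn=\mu/\mu_1$,
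\begin{equation}\label{E:parabolic}
-\mu_1^{-1}\Re P(\mu+i\bxi)=1-|\mu|^2+q_\bn(\bxi)\gtrsim\la\bxi\ra^2 .
\end{equation}
Suppose that $e^{\mu\cdot\bx/2}W$ is subexponential in $H^s$, where $s>\frac12$. Then $e^{\mu\cdot\bx}W^2$ is subexponential in $H^r$ for $r<\min(s,2s-\frac32)$. By \eqref{E:parabolic}, the operator in \eqref{E:g} gains any amount less than one derivative. The right side of \eqref{E:g} is holomorphic in $\lambda$ along $\zeta=\lambda\mu+i\bxi$, $0<\Re\lambda<1$. So by the Paley-Wiener theorem it is still the transform of $W$. Therefore $e^{\mu\cdot\bx}W$ is subexponential in $H^r$ for $r<\min(s+1,2s-\frac12)$.

By Step 1 and interpolation with $H^1$, the hypothesis holds with $s=\frac9{10}$ and with $2^{-l}\mu$ in place of $\mu$, for all large $l$. Doubling $l$ times gives the claim for all $\mu\in\Gamma$ and all $s$. It extends to the convex hull of $\Gamma$, which contains the ball $|\mu|<\sqrt3/2$. The same argument preserves boundedness in $t$. \qed

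\section{Analytic continuation along the characteristic variety}\label{S:cont}

In this section $\zeta\in\mathbb C^2$ and $d>0$. We set $\zeta^\pm=(0,\pm\sqrt d)$ and
\begin{gather*}
P=\zeta_1(\zeta^2-d),\qquad\Sigma=\{\zeta^2=d\},\\
N(\zeta)=3(\Re\zeta_1)^2+(\Re\zeta_2)^2,\qquad\cT_\rho=\{N<\rho\}.
\end{gather*}

\begin{lemma}[continuation]\label{L:cont}
Let $0<\rho<\rho'$, and let $g$ be holomorphic on $\cT_\rho\cup(\cT_{\rho'}\setminus\{\Re P=0\})$.
\begin{enumerate}
\item $g$ extends holomorphically to $\cT_{\rho'}\setminus\Sigma$.
\item If $\rho'\le d$, or if $g$ extends near $\zeta^+$ and $\zeta^-$, then $g$ extends to $\cT_{\rho'}$.
\item If $|g|\lesssim|P|/|\Re P|$ at the points near $\zeta^\pm$ where $\zeta_1$ is imaginary, then $g$ extends near $\zeta^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the set of points of $\cT_{\rho'}$ near which $g$ has no holomorphic extension. It is relatively closed, lies in $\{\Re P=0\}$, and misses $\cT_\rho$. Local extensions are compatible, since $\{\Re P=0\}$ has empty interior. We call the curves $\{P=i\tau\}$, $\tau\in\R$, \emph{leaves}. The only critical points of $P$ on the leaves are $\zeta^\pm$.

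\emph{Step 1: away from $\zeta^\pm$, $Z$ is open in each leaf.} This is Hartogs' argument. Take local coordinates $(w,p)$ on a bidisc $D\times D'$, with $p=P-i\tau$. Suppose that $g$ extends near one point $(w_0,0)$. For small $r>0$, write $g=\sum a_l(w)(p-r)^l$. Then $a_l=O((r/2)^{-l})$ locally uniformly on $D$. Near $w_0$ we also have $a_l=O(r_0^{-l})$, with $r_0$ independent of $r$. By the two-constants theorem, on any smaller concentric disc the radius of convergence is at least $(r/2)^{1-\vartheta}r_0^\vartheta$, with $\vartheta>0$ independent of $r$. This exceeds $r$ when $r$ is small. The sum agrees with $g$ on both sides of $\Re p=0$, because it does so near $w_0$. Hence $Z$ misses $D\times\{0\}$.

\emph{Step 2: if $\tau\ne0$, then $N$ has no positive local minimum on the leaf.} Following \cite{GH}, put $\zeta_1=w+w'$ and $\zeta_2=\sqrt3(w-w')$, with $w=a+ib$ and $w'=a'+ib'$. Then
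$$P=\pi(w)+\pi(w'),\qquad\pi(w)=4w^3-dw,\qquad N=6(a^2+a'^2).$$
At a critical point of $N$ on the leaf, $a\pi'(w')=a'\pi'(w)$. Since $\pi'<0$ on the imaginary axis, $N>0$ forces $aa'\ne0$. The imaginary part of this equation then gives $b=b'$, and the real part gives
$$(a-a')(12aa'+12b^2+d)=0 .$$
Also $0=\Re P=4(a^3+a'^3)-(12b^2+d)(a+a')$. There are two cases.

If $a=a'$, then $\zeta=(z_0,0)$ with $(\Re z_0)^2=3(\Im z_0)^2+d$. Let $\omega=3z_0-d/z_0$, so that $\Re\omega=\theta\Re z_0$ with $\theta=3-d/|z_0|^2\in[2,3)$. Nearby, the leaf is $\zeta_1=z_0-\zeta_2^2/\omega+O(\zeta_2^4)$. For $\zeta_2=\epsilon\omega$ we get
$$N=(\Re z_0)^2\big(3-\theta(6-\theta)\epsilon^2\big)+O(\epsilon^4),$$
so the point is not a local minimum.

If $a\ne a'$, the two equations give $4(a+a')^3=0$. Then $\zeta_1=is$, $\zeta_2^2=3s^2+d$ and $\tau=2s^3$, with $s\ne0$ real. Move along the leaf with $\zeta_1=ise^{i\varphi}\cos\varphi$. Then
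$$\zeta_2^2=d+s^2e^{2i\varphi}\cos^2\varphi+2s^2(1-i\tan\varphi).$$
It follows that $\Im\zeta_2=O(\varphi^3)$ and
$$N=3(\Re\zeta_1)^2+\Re(\zeta_2^2)+(\Im\zeta_2)^2=d+3s^2-s^2\sin^4\varphi+O(\varphi^6).$$
Again the point is not a local minimum.

\emph{Step 3: proof of (1) and (2).} Suppose that $Z$ meets a leaf with $\tau\ne0$, and take a sequence minimizing $N$ on the intersection. By Steps 1 and 2 it must tend to infinity. Far out in $\cT_{\rho'}$, the leaf is a graph $\zeta_1=O(|\zeta_2|^{-2})$. Moving $\Re\zeta_2$ to $0$ along this graph gives a path in $\cT_{\rho'}$ which ends in $\cT_\rho$. By Step 1 the path stays in $Z$, a contradiction.

The leaf $\tau=0$ is $\{\zeta_1=0\}\cup\Sigma$. The part of the first component in $\cT_{\rho'}\setminus\{\zeta^\pm\}$ is connected and meets $\cT_\rho$. This proves (1). On $\Sigma$, write $\zeta=\sqrt d(\sin\vartheta,\cos\vartheta)$. Then
$$N=d\cosh^2(\Im\vartheta)\,(1+2\sin^2(\Re\vartheta)).$$
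So $N\ge d$ on $\Sigma$, and each point of $\Sigma\cap\cT_{\rho'}$ is joined within this set to $\zeta^+$ or $\zeta^-$. This proves (2).

\emph{Step 4: proof of (3).} Near $\zeta^\pm$, use the coordinates $\zeta_1$ and $s=\zeta^2-d$, and expand $g=\sum_{l\in\mathbb Z}g_l(\zeta_1)s^l$. For imaginary $\zeta_1\ne0$ we have $|g|\lesssim|s|/|\Im s|$. Integrating $(s^2-\epsilon^2)s^lg$ over $|s|=\epsilon$ gives $g_{-l-3}-\epsilon^2g_{-l-1}=O(\epsilon^{l+3})$ for $l\ge0$. Hence all coefficients of negative index vanish for imaginary $\zeta_1$, and so they vanish identically.
\end{proof}

\section{The decay of $W$ is uniform in time}\label{S:uniform}

In this section, we prove Lemma \ref{L:uniform}. We restrict to $\zeta_3=0$ and use Lemma \ref{L:cont} with $d=1$. By Lemma \ref{L:decay}, $g(t,\cdot)$ is holomorphic on $\cT_{3/4}$, while $f(t,\cdot)$ is holomorphic on $\cT_3$ and locally uniformly subexponential. So \eqref{E:g} extends $g$ to $\cT_3\setminus\{\Re P=0\}$. The function $h=(1-\zeta^2)g$ satisfies there
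\begin{equation}\label{E:h}
h(t,\zeta)=\pm P\int_0^\infty e^{\mp sP}f(t\pm s,\zeta)\,ds,\qquad\pm\Re P>0 .
\end{equation}
By Lemma \ref{L:cont}(1), it is holomorphic on $\cT_3\setminus\Sigma$.

\emph{Step 1: time averages.} Let $\mu\in\cT_3$ be real, with $P(\mu)=0$ and $\nabla P(\mu)\ne0$, and suppose that $h(0,\cdot)$ is bounded near $\mu$. We claim that
\begin{equation}\label{E:average}
\sup_{T\ge1}\frac1T\int_{-T}^Tf(s,\mu)\,ds<\infty .
\end{equation}
Indeed, at $\mu_\pm=\mu\pm T^{-1}\nabla P(\mu)$ we have $\pm P\sim1/T$ for large $T$. Since $f\ge0$ at real points, \eqref{E:h} bounds $\frac1T\int_0^Tf(\pm s,\mu_\pm)\,ds$. For $|\bx|\le T$ we have $e^{\mu\cdot\bx}\lesssim e^{\mu_\pm\cdot\bx}$. For $|s|\le T$, the region $|\bx|>T$ contributes $O(e^{-\kappa T})$ to $f(s,\mu)$. The claim follows.

\emph{Step 2: $h$ is holomorphic and conserved on $\Sigma$.} Step 1 applies at $\mu=(0,\pm\frac32)$. If $\zeta$ is near $\zeta^\pm$ and $\zeta_1$ is imaginary, then $|f(s,\zeta)|$ is bounded by the sum of the values of $f$ at these two points. Thus \eqref{E:h} gives $|h(0,\zeta)|\lesssim|P|/|\Re P|$. By Lemma \ref{L:cont}, $h(0,\cdot)$ is holomorphic on $\cT_3$. Since
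$$h(t,\zeta)=e^{tP}h(0,\zeta)-P\int_0^te^{(t-s)P}f(s,\zeta)\,ds,$$
so is $h(t,\cdot)$, and $h(t,\zeta)=h(0,\zeta)$ on $\Sigma$.

\emph{Step 3: conclusion.} Let $\be=(1,1,0)/\sqrt2$, so that $\be\in\Sigma$ and $\frac65\be\in\cT_3$. Define $\ell(t)$ as in \S\ref{S:decay}, now with $X=\be\cdot\bx$. Let $\frac12\le r\le\frac65$ and $\mu=\frac r2\be\in\Gamma$. Differentiating $\|e^{\mu\cdot\bx}W\|_{L^2}^2$ and using \eqref{E:parabolic} and \eqref{E:cubic}, with $\eta$ small, we get
$$\partial_tf(t,r\be)\le-\kappa f(t,r\be)+Ce^{r\ell(t)} .$$
In the other direction, \eqref{E:mass} shows that the mass near a cube is Lipschitz in time. Hence, for some $s_0>0$,
\begin{equation}\label{E:twosided}
\begin{gathered}
f(t,r\be)\lesssim\int_0^\infty e^{r\ell(t-s)-\kappa s}\,ds,\\
f(t+s,r\be)\gtrsim e^{r\ell(t)}\quad\text{for }|s|\le s_0 .
\end{gathered}
\end{equation}
By Step 2, \eqref{E:average} holds at $\mu=\be$. So $\ell(t)\le\log(2+|t|)+C$.

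Suppose that $\sup\ell=\infty$. Choose $t_n$ at which $\ell(t)-2\log(1+|t|/n)$ is within $1$ of its supremum. Then $\ell(t_n)\to\infty$, and $\ell(t_n+s)\le\ell(t_n)+1+2\log(1+|s|)$. By \eqref{E:twosided},
$$e^{-r\ell(t_n)}f(t_n+s,r\be)\lesssim\la s\ra^3 .$$
Near $\lambda=1$, use $p=P(\lambda\be)$ as a coordinate, and set $h_n(p)=e^{-\lambda\ell(t_n)}h(t_n,\lambda\be)$. By \eqref{E:h}, $|h_n(p)|\lesssim|\Re p|^{-4}$. Thus $(p^2+\epsilon^2)^4h_n$ is bounded on a small circle $|p|=\epsilon$, uniformly in $n$. A subsequence of $h_n$ therefore converges near $0$ to a holomorphic function $h_\infty$. By Step 2,
$$h_\infty(0)=\lim e^{-\ell(t_n)}h(0,\be)=0 .$$
On the other hand, \eqref{E:h} and the lower bound in \eqref{E:twosided} give $h_\infty(p)\gtrsim|p|$ for small real $p$ of both signs. This contradicts differentiability at $0$.

So $\ell$ is bounded above, and $\int e^{\be\cdot\bx}W^2$ is bounded by \eqref{E:twosided}. Rotations about the $x$-axis and the reflection $W(-t,-\bx)$ complete the proof. \qed

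\section{$W$ is stationary}\label{S:stationary}

In this section, we prove Lemma \ref{L:stationary}. Let $V=\partial_tW$. For a function $Y(t,\bx)$ and $\mu=(\mu_1,\mu_2,0)$, put
$$
Y^*(\zeta)=\sup_t\Big|\int e^{\zeta\cdot\bx}Y\,d\bx\Big|,\qquad\|Y\|_\mu=\int_{\R^3}Y^*(\mu+i\bxi)\,d\bxi .
$$
Then $|e^{\mu\cdot\bx}Y|\lesssim\|Y\|_\mu$ and $\|WV\|_{\mu+\mu'}\lesssim\|W\|_{\mu'}\|V\|_\mu$. By Lemmas \ref{L:decay} and \ref{L:uniform}, there is $\gamma>0$ such that $|W|+|V|\lesssim e^{-2\gamma|\bx|}$, and such that $\|W\|_\mu$ and $\|V\|_\mu$ are bounded for $|\mu|\le\gamma$.

Say that $\rho$ is \emph{good} if $e^{\mu\cdot\bx}V\in L^\infty_tL^1_\bx$ and $\|V\|_\mu<\infty$, locally uniformly in $N(\mu)<\rho$. Small $\rho$ are good. We show that if $\rho$ is good, then so is $\rho'=(\sqrt\rho+\gamma)^2$.

Fix $\zeta_3=i\xi_3$, and let $d=1+\xi_3^2$. Now let $g$ and $f$ denote the transforms of $V$ and $2WV$. Then $f$ is holomorphic on $\cT_{\rho'}$, locally bounded uniformly in $t$, and $\partial_tg=Pg+\zeta_1f$ on $\cT_\rho$. Formula \eqref{E:g} extends $g$ to $\cT_{\rho'}\setminus\{\Re P=0\}$, with
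\begin{equation}\label{E:resolvent}
|g(t,\zeta)|\le2|\zeta_1|\,(WV)^*(\zeta)/|\Re P| .
\end{equation}

If $d<\rho'$, then $h=(d-\zeta^2)g$ extends near $\zeta^\pm$ by Lemma \ref{L:cont}(3). We check that it vanishes on $\Sigma$. The means $\epsilon\int_0^\infty e^{-\epsilon s}f(t+s,\zeta)\,ds$ form a normal family on $\cT_{\rho'}$. They tend to $0$ with $\epsilon$ when $\Re\zeta$ is small, because $2WV=\partial_t(W^2)$. So they tend to $0$ locally uniformly on $\cT_{\rho'}$. Approach a point of $\Sigma$ with $\zeta_1\ne0$ through points where $P=\epsilon>0$. Then \eqref{E:h} shows that $h$ vanishes there. Thus $g$ extends near $\zeta^\pm$. In all cases, Lemma \ref{L:cont}(2) shows that $g(t,\cdot)$ is holomorphic on $\cT_{\rho'}$.

We next remove the denominator in \eqref{E:resolvent}. Let $D\subset\mathbb C$ be the disc of small radius $\delta$ about $0$. For a real polynomial $R$ of degree at most $3$ on $D$, the Remez inequality shows that the average of $\log|R|$ is at least $\log\sup_D|R|-C$. The polynomial $w\mapsto P(\zeta_1+w,\zeta_2)$ has leading terms $w^3+3\zeta_1w^2$, so the supremum of its real part in modulus is $\gtrsim_\delta\la\zeta_1\ra$. Since $\log|g|$ is subharmonic, \eqref{E:resolvent} and Jensen's inequality give
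$$
\sup_t|g(t,\zeta)|\lesssim_\delta\int_D(WV)^*(\zeta_1+w,\zeta_2,\zeta_3)\,dA(w),
$$
uniformly in $\Im\zeta$. Hence $\int\sup_t|g(t,\mu+i\bxi)|\,d\bxi$ is locally bounded in $N(\mu)<\rho'$. Shifting the contour in the Fourier inversion formula shows that $e^{\mu\cdot\bx}V$ is bounded for these $\mu$. Interpolation with $|V|\lesssim e^{-2\gamma|\bx|}$ puts it in $L^\infty_tL^1_\bx$. So $\rho'$ is good.

Thus every $\rho$ is good. Finally, take $\zeta_1$ imaginary and $\zeta_2=r+i\xi_2$. Then $|\Re P|=2|\zeta_1r\xi_2|$. Repeating the last argument with a disc of radius $\gamma$ in the variable $\zeta_2$, we obtain for large $r$
$$
\|V\|_{(0,r,0)}\le\frac Cr\sup_{|r'-r|\le\gamma}\|WV\|_{(0,r',0)}\le\frac{C'}r\|V\|_{(0,r,0)} .
$$
Here $C'$ does not depend on $r$, and the norms are finite. Hence $V=0$. \qed

\section{Proof of the averaged flux estimate}\label{S:flux}

In this section, we prove Proposition \ref{P:flux}. The density $G$ is affine in $(\sigma,\bw)$. The values of $(\sigma_n,\bw_n)$ lie well inside a simplex of size $O(\epsilon)$ centered at $(c,0)$. Absorbing the square roots of the barycentric coordinates into $\chi_n$, we may assume that $\sigma$ and $\bw$ are constant. We also pass to a subsequence realizing the $\limsup$.

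\emph{Step 1: a limiting measure.} Let $\mathcal B$ be the weak closure in $H^1$ of the set of all $u(t,\cdot+\bx)$. It is compact and metrizable and contains $0$. The flow and the translations act on it continuously. On $\mathcal B\setminus\{0\}$, define $\nu_n$ by
$$
\int\Phi\,d\nu_n=\frac1{T_n}\int_{I_n}\!\int\chi_n^2(t,\bx)\,\Phi\big(u(t,\cdot+\bx)\big)\,d\bx\,dt .
$$
A compact subset of $\mathcal B\setminus\{0\}$ lies in some set $\{\|\phi\|_{L^2(|\bx|<R)}\ge\eta\}$. By conservation of mass, $u(t,\cdot+\bx)$ belongs to it for a set of $\bx$ of bounded measure. So a subsequence of $\nu_n$ converges vaguely to a Radon measure $\nu$. Since $\chi_n$ varies slowly, $\nu$ is invariant under the flow and under translations. It is carried by limit profiles.

Let $\psi=R^{-3/2}\psi_0(\bx/R)$, where $\psi_0$ is smooth, positive in the open unit ball and zero outside it, with $\int\psi_0^2=1$. For a density $\mathsf d$, write $\mathsf d_\psi(\phi)=\int\psi^2\mathsf d[\phi]$. By Fubini's theorem and \eqref{E:smoothing}, the quantity to be estimated is $\int G_\psi\,d\nu_n+o(1)$. By \eqref{E:smoothing} and lower semicontinuity, $\|\phi\|_{H^2(|\bx|<R)}^2$ is $\nu$-integrable.

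Set $G_\psi(\phi)=-\infty$ if $\psi\phi\notin H^2$. Then $G_\psi$ is bounded above and upper semicontinuous on $\mathcal B$. Indeed, along a sequence on which it is bounded below, $\psi\phi$ is bounded in $H^2$ by Lemma \ref{L:coercive}. All terms then converge, except for a negative definite form in $\nabla^2(\psi\phi)$.

Where $\|\phi\|_{L^2(|\bx|<R)}$ is small, Lemma \ref{L:coercive} gives $G_\psi(\phi)\lesssim R^{-5}\|\phi\|_{H^1(|\bx|<R)}^2$. The $\nu_n$-integral of this bound is $O(R^{-2})$. Splitting with continuous compactly supported cutoffs that increase to $1$, we conclude that
\begin{equation}\label{E:limit}
\limsup_n\int G_\psi\,d\nu_n\le\int G_\psi\,d\nu+CR^{-2}.
\end{equation}

\emph{Step 2: centering.} Let $\Xi$ be smooth, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac34,1]$. For $\phi\ne0$, define $\ba(\phi)$ by
$$
a_l(\phi)=\int_\R\Big[\mathbf 1_{b>0}-\Xi\Big(\frac1{M(\phi)}\int\Theta(b-x_l)\,\phi^2\,d\bx\Big)\Big]\,db .
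$$
This map is continuous on $H^1\setminus\{0\}$ and commutes with translations. By \eqref{E:mass}, $\ba(t)=\ba(U(t))$ satisfies $|\ba'|\lesssim1/M(U)$ along any nonzero solution in $\mathcal B$.

Let $\mathbb P$ be the image of the measure $m_\psi\,d\nu$ under $\phi\mapsto\phi(\cdot+\ba(\phi))$. Its total mass is at most $M(u)$. Insert the identity $1=M(\phi)^{-1}\int m_\psi(\phi(\cdot+\bx))\,d\bx$ and use the translation invariance of $\nu$. For translation invariant $\Phi$, this gives
\begin{equation}\label{E:transport}
\int\Phi\,\mathsf d_\psi\,d\nu=\int\Phi(\phi)\,\frac{\int\mathsf d[\phi]\,d\bx}{M(\phi)}\,d\mathbb P(\phi).
\end{equation}
Apply the same computation to the mass density of the solution at another time. By conservation of mass, it shows that $\mathbb P$ does not depend on $\psi$, and that it is invariant under the centered flow $W(t)=U(t,\cdot+\ba(t))$. Letting $R\to\infty$ in \eqref{E:limit}, it remains to bound the right side of \eqref{E:transport} for $\Phi=1$ and $\mathsf d=G$.

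\emph{Step 3: ergodic components.} Consider an ergodic component of $\mathbb P$, with expectation $\mathbb E$. On it $M$ and $E$ are constant. By \eqref{E:transport}, we may assume that $\mathbb E\|W\|_{H^2}^2<\infty$. Put $\bv=\mathbb E\,\ba'$. Use \eqref{E:mass} and \eqref{E:energy} with the weight $R\phi_0((\bx-\ba(t))/R)$, where $\phi_0\in C_c^\infty$ equals $x_l$ near $0$. The left sides have expectation zero. Letting $R\to\infty$, we find
$$\mathbb E\int\bj=M\bv,\qquad\mathbb E\int\bk=E\bv .$$
Hence
\begin{equation}\label{E:EG}
\mathbb E\int G=(\bn\cdot\bv-\sigma)F_c+\bw\cdot(\bv-c\bi)M .
\end{equation}
A Borel probability measure on $H^1$ is inner regular. So by Birkhoff's theorem, almost every $U$ is tight in both time directions, with $\ba(t)/t\to\bv$ and with time average of $\int\bj$ equal to $M\bv$.

Suppose that $\bv\in\mathcal C$. Then almost every $U$ is stalled, so $F_c\ge(c-\beta_*)M$. Also $\bn\cdot\bv\le-\kappa|\bv|$. Thus \eqref{E:EG} is negative if $\epsilon_0$ is small.

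Suppose that $\bv\notin\mathcal C$. We verify \eqref{E:trapped}. Given $\eta>0$, there is $R$ such that $\int_{|\bx|>R}W^2\le\eta$ outside a set of times of density less than $\eta$. So each large $t$ is within $2\eta|t|$ of a time where this bound holds. By \eqref{E:mass}, over such an interval the mass under a cutoff of scale $\epsilon'|t|$ changes by $O(\eta/\epsilon')$. As $\eta$ is arbitrary, \eqref{E:trapped} follows. By Proposition \ref{P:Liouville}, $U$ is a solitary wave and $\bv=v\bi$. Then \eqref{E:EG} equals
$$
\big[-(v-c)^2+(\sigma-c+w_1)(v-c)\big]M\le C\epsilon^2M .
$$
Dividing by $M$ and integrating over the components completes the proof. \qed

\section{Monotonicity and persistence of extremal cuts}\label{S:mon}

Fix an admissible $\bn$ and $c>\beta_*$.

\begin{lemma}[monotonicity]\label{L:mon}
Let $b(t)$ and $L(t)$ be affine on $[t_1,t_2]$. Write $\cut(t)=(t,b(t),L(t))$ and $L_-=\min L$.
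\begin{enumerate}
\item There is $\eta(c)>0$, locally bounded below in $c$, with the following property. If $|b'-c|+|L'|\le c/2$, $L'\ne0$, and the zone of $\cut(t)$ always carries mass at most $\eta(c)$, then
$$
F_c(\cut(t_2))-F_c(\cut(t_1))+\kappa\int_{t_1}^{t_2}\|\chi u\|_{H^1}^2\frac{dt}L\le\frac C{|L'|L_-^2},
$$
with $\chi$ as in \eqref{E:cut}. The same holds with $M$ in place of $F_c$.
\item There is $C_1$ such that for each small $\epsilon>0$ there is $L_0$ with the following property. If $|b'-c|\le4\epsilon$, $|L'|\le\epsilon$, $t_1\ge L_0$, $L_-\ge L_0$ and $t_2-t_1\le L_-/\epsilon$, then
$$F_c(\cut(t_2))\le F_c(\cut(t_1))+C_1\epsilon .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from \eqref{E:cut}, \eqref{E:mass} and Lemma \ref{L:coercive}, since the error is $C\int L^{-3}dt$. For (2), fix $\epsilon$ and take any sequence of such moving cuts with $t_1,L_-\to\infty$. Apply Proposition \ref{P:flux} with $T_n=L_-/\epsilon$, $\chi_n^2=(L_-/L)\chi^2$ and $|\sigma-c|\le5\epsilon$. By \eqref{E:cut} and \eqref{E:smoothing}, the increment of $F_c$ is at most $\epsilon^{-1}C(5\epsilon)^2+o(1)$.
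\end{proof}

The errors in (2) cannot be summed over infinitely many scales. The next lemma uses (2) only to verify the hypothesis of (1).

\begin{lemma}[persistence]\label{L:persist}
Let $\delta>0$, let $\epsilon$ be small depending on $\delta$, and let $t_0$ and $L$ be large depending on $\epsilon$. Put
$$L(s)=L+\epsilon s,\qquad\cut(s,\theta)=\big(t_0+s,\ b_0+cs+\theta L(s),\ L(s)\big).$$
Suppose that $F_c(\cut(0,0))\le F_*+\delta/4$, and that for $0\le s\le S$ and $|\theta|\le2$,
\begin{equation}\label{E:implication}
F_c(\cut(s,\theta))\le F_*+\delta\quad\Longrightarrow\quad|M(\cut(s,\theta))-M_*|\le\eta(c)/2 .
\end{equation}
Then $F_c(\cut(s,0))\le F_*+\delta/2$ for $0\le s\le S$. Moreover, the zone of $\cut(s,0)$ carries mass at most $\eta(c)$ for $L/\epsilon\le s\le S$.

The same holds backward in time, for the cuts $(t_0-s,b_0-cs+\theta L(s),L(s))$, with $-F_c$ in place of $F_c$, provided $t_0-S$ is large.
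\end{lemma}

\begin{proof}
For $s\le L/\epsilon$, Lemma \ref{L:mon}(2) gives $F_c(\cut(s,0))\le F_*+\delta/4+C_1\epsilon$. For $s\ge L/\epsilon$, define $s'$ by $L(s')=L(s)/2$. Suppose that the bound on $F_c$ is known at $s'$. The cuts $\cut(s,\pm2)$ are reached from $\cut(s',0)$ with speeds $c\pm4\epsilon$ in time $L(s')/\epsilon$. By Lemma \ref{L:mon}(2), both have $F_c\le F_*+\delta$. By \eqref{E:implication}, their masses differ by at most $\eta(c)$. The difference of their weights is nonnegative and equals $1$ on the zone of $\cut(s,0)$. So this zone carries mass at most $\eta(c)$.

We now argue by induction over the dyadic ranges of $L(s)$. At each stage, Lemma \ref{L:mon}(1) applies on all of $[L/\epsilon,s]$ and gives
$$F_c(\cut(s,0))\le F_*+\delta/4+C_1\epsilon+C\epsilon^{-1}L^{-2}\le F_*+\delta/2 .$$
The backward statement has the same proof, as Lemma \ref{L:mon} allows $L'<0$.
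\end{proof}

\section{Persistence implies resolution}\label{S:resolution}

Fix an admissible $\bn$. Let $\mathcal R\subset\R^2$ be the compact set of limits of $(M(\cut_n),E(\cut_n))$ along cuts with $t_n\to\infty$ and $L_n\to\infty$. It contains $(0,0)$ and $(M(u_0),E(u_0))$. Define
$$\Psi(c)=\min_{(M,E)\in\mathcal R}(6E+cM).$$
This function is concave. It vanishes for large $c$, by the Gagliardo-Nirenberg inequality applied to $\Theta(\frac{X-b}L)^{1/2}u$. The mass of any minimizer lies between $\Psi'(c+)$ and $\Psi'(c-)$.

\emph{Step 1: empty wedges.} Let $c>\beta_*$, and suppose that $\Psi'(c-)-\Psi'(c+)<\eta(c)/2$. By compactness there is $\delta>0$ such that \eqref{E:implication} holds for all cuts with $t$ and $L$ large, with $F_*=\Psi(c)$ and $M_*=\Psi'(c+)$. Apply Lemma \ref{L:persist} with $S=\infty$ to a nearly minimizing cut. We find that the wedge $|X-ct|\le\epsilon t/2$ carries mass at most $\eta(c)$ for all large $t$.

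By Lemma \ref{L:mon}(1), $M$ and $E$ converge along every family of cuts $(t,c't,\epsilon't)$ whose zones lie in this wedge. The same estimate, for the cuts $(t,ct,\epsilon t/2)$, shows that $\|u(t)\|_{H^1(|X-ct|\le\epsilon t/4)}\to0$ along some sequence of times. So all families in this narrower wedge have the same limit $\mathfrak p(c)\in\mathcal R$. The mass and the energy between two such families therefore tend to $0$. By interpolation, the cubic part of the energy does too. Hence, as $t\to\infty$,
\begin{equation}\label{E:empty}
\|u(t)\|_{H^1(|X-ct|\le\epsilon t/10)}\to0 .
\end{equation}
We may repeat Lemma \ref{L:persist} with arbitrarily small $\delta$ and smaller $\epsilon$. This shows that $\mathfrak p(c)$ is a minimizer for $\Psi(c)$.

All but countably many $c'$ near $c$ satisfy the same hypothesis, and $\mathfrak p(c')=\mathfrak p(c)$ by \eqref{E:empty}. So $\Psi$ is affine near $c$. We conclude that $\Psi$ is piecewise affine on $(\beta_*,\infty)$, and that its corners are locally finite there. Moreover, \eqref{E:empty} holds around every $c$ which is not a corner. Above the last corner, $\mathfrak p(c)=(0,0)$, so $u(t)\to0$ in $H^1(X>ct)$.

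\emph{Step 2: $F_c$ is the same on all cuts through a cluster.} Let $c$ be a corner, and let $c$ be the only corner in $[c-\epsilon_1,c+\epsilon_1]\subset(\beta_*,\infty)$. Denote by $\mathfrak p^\pm$ the values of $\mathfrak p$ on its two sides. By continuity of $\Psi$, $F_c(\mathfrak p^\pm)=\Psi(c)$. Let $\mathcal R'\subset\mathcal R$ be the compact set of limits along cuts that also satisfy
$$\limsup\big(|b_n/t_n-c|+L_n/t_n\big)\le\epsilon_1 .$$
We claim that
\begin{equation}\label{E:constant}
F_c=\Psi(c)\quad\text{on }\mathcal R' .
\end{equation}

The lower bound holds by definition. Let $\Psi^+(c')=\max_{\mathcal R'}F_{c'}$. This function is convex. Take $c'>c$ close to $c$ at which it is differentiable, so that the maximizer is unique. A cut of width $L$ is an average of cuts of width $\sqrt L$, up to an error $O(L^{-1/2})$. So there is a maximizing sequence with $L_n=o(t_n)$. If $b_n/t_n$ does not tend to $c$, the maximizer is $\mathfrak p^+$ or $\mathfrak p^-$ by Step 1.

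Otherwise, apply the backward form of Lemma \ref{L:persist}, with speed $c'$, $S=t_n/2$, any small $\delta$, and $\epsilon<(c'-c)/2$. The cuts involved stay in the range defining $\mathcal R'$. So uniqueness of the maximizer gives \eqref{E:implication}. At time $t=t_n/2$, the central cut has position $ct-(c'-c)t+o(t)$ and width $\epsilon t+o(t)$. Its zone lies in the empty region behind the cluster. Therefore $F_{c'}(\mathfrak p^-)\ge\Psi^+(c')-\delta/2$.

In either case $\Psi^+(c')=\max F_{c'}(\mathfrak p^\pm)$. Letting $c'\searrow c$ proves \eqref{E:constant}.

\emph{Step 3: limit profiles in the cluster are solitary waves.} Let $U\ne0$ be the limit profile of $u(t_n,\cdot+\bx_n)$, where $\bn\cdot\bx_n/t_n\to c$. Let $T_n\to\infty$ be arbitrary. Let $\phi\in C_c^\infty(\R^3)$ equal $1$ near $0$ and be supported in $|X|<\frac12$. After thinning $(t_n,\bx_n)$, we may assume that $T_n=o(t_n)$ and that
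$$\sup_{|t|\le T_n}\|u(t_n+t,\cdot+\bx_n)-U(t)\|_{L^2(|\bx|\le T_n^2)}\to0 .$$
Put
\begin{align*}
A_n(t)&=F_c(t_n+t,\ \bn\cdot\bx_n+ct,\ T_n),\\
B_n(t)&=\int\phi\Big(\frac{\bx-\bx_n-ct\bi}{T_n}\Big)u^2(t_n+t)\,d\bx .
\end{align*}
For small real $\epsilon$, the derivative of $A_n+\epsilon B_n$ is $T_n^{-1}\int\chi^2G$, up to terms whose integral over $|t|\le T_n$ tends to $0$. Here $\sigma=c$ and $\bw=\epsilon\chi^{-2}\nabla\phi=O(\epsilon)$. By Proposition \ref{P:flux}, the increment of $A_n+\epsilon B_n$ over $[0,T_n]$ or $[-T_n,0]$ is at most $C\epsilon^2+o(1)$. By \eqref{E:constant}, the increment of $A_n$ tends to $0$. Since $\epsilon$ is arbitrarily small and of either sign, the increment of $B_n$ tends to $0$. Hence
$$\int\phi\Big(\frac{\bx\mp cT_n\bi}{T_n}\Big)U^2(\pm T_n)\,d\bx\to M(U).$$
This is \eqref{E:trapped} with $\bv=c\bi$. By Proposition \ref{P:Liouville}, $U(0)$ is a translate of $Q_c$.

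\emph{Step 4: decomposition of the cluster.} Let $w(t)=\psi(X/t)u(t)$, where $\psi$ is smooth, equals $1$ near $c$, and is supported in $(c-\epsilon_1,c+\epsilon_1)$. By Step 1,
$$M(w(t))\to\Psi'(c-)-\Psi'(c+),\qquad F_c(w(t))\to0 .$$
Given $t_n\to\infty$, apply the $H^1$ profile decomposition \cite{HmK} to $w(t_n)$. By Steps 1 and 3, each nonzero profile is a translate of $Q_c$. So, along a subsequence,
$$w(t_n)=\sum_{j=1}^JQ_c(\cdot-\bx_j^n)+r_n,$$
where $|\bx_i^n-\bx_j^n|\to\infty$ and $r_n\to0$ in $L^3$, and the mass and energy decouple. Since $F_c(Q_c)=0$, we get $3\|\nabla r_n\|_{L^2}^2+c\|r_n\|_{L^2}^2\to0$. Then $JM(Q_c)=\Psi'(c-)-\Psi'(c+)$, so $J$ does not depend on the sequence.

Thus, as $t\to\infty$, $w(t)$ approaches a sum of $J$ translates of $Q_c$ whose separation tends to infinity. Near each center, the function $\ba\mapsto\la u(t),Q_c(\cdot-\ba)\ra$ has a unique, nondegenerate critical point. By the implicit function theorem, these points form $J$ curves $\ba_j(t)$ of class $C^1$. Differentiating $\la u,\nabla Q_c(\cdot-\ba_j)\ra=0$, and using $u(t,\cdot+\ba_j(t))\rightharpoonup Q_c$, gives $\ba_j'\to c\bi$.

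\emph{Step 5: conclusion.} Collect the solitary waves from all corners. We obtain item (1) of Theorem \ref{T:main}, and the convergence in item (2) on the half-spaces $X>\beta t$. Since $\ba_j(t)/t\to c_j\bi$, a solitary wave found for one admissible $\bn$ is also found for any other. So the family does not depend on $\bn$. The region in item (2) is covered by finitely many half-spaces $\bn\cdot\bx>\beta t$, which proves (2). Finally, for $c>\beta_*$,
$$-\sum_j(c_j-c)_+M(Q_{c_j})=\Psi(c)\le6E(u_0)+cM(u_0),$$
which is item (4). \qed

\section{Estimates for the critical speed}\label{S:speed}

\begin{proof}[Proof of Lemma \ref{L:stalled}]
Let $A=\|U_x\|_{L^2}^2$, $B=\|\nabla_\by U\|_{L^2}^2$, $K=\int U^3$, and
$$J=\int j_1=-3A-B+\tfrac43K .$$
The sharp Gagliardo-Nirenberg inequality \cite{Wei} reads $\int\phi^3\le2M(Q)^{-1/2}M(\phi)^{3/4}\|\nabla\phi\|_{L^2}^{3/2}$. Applied to $U(x/\sqrt3,\by)$, it gives
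$$K\le2\cdot3^{1/4}M(Q)^{-1/2}M^{3/4}(A/3+B)^{3/4}.$$
Minimizing over the value of $A/3+B$, we obtain
$$6E+\tfrac34J=\tfrac94(A/3+B)-K\ge-\tfrac49\bar c(M)M .$$
Averaging in time proves the first claim.

Now let $U$ be confined. Take $\boldsymbol\psi(\by)=R\boldsymbol\psi_0(\by/R)$, where $\boldsymbol\psi_0\in C_c^\infty$ equals $\by$ near $0$. Put
$$D=\boldsymbol\psi\cdot\nabla_\by+\tfrac12\operatorname{div}\boldsymbol\psi,\qquad\Lambda=\partial_x(\partial_x^2-\epsilon^2)^{-1},\qquad\Pi=\Lambda\partial_x .$$
The operators $D$ and $\Lambda$ are antisymmetric and commute. The quantity $\mathcal V=\la\Lambda DU,U\ra$ is bounded in time. With $\tilde U=\Pi^{1/2}U$,
\begin{align*}
\mathcal V'={}&-2\int\partial_i\psi_l\,\partial_i\tilde U\,\partial_l\tilde U+\frac12\int(\Delta\operatorname{div}\boldsymbol\psi)\,\tilde U^2\\
&+\frac13\int(\operatorname{div}\boldsymbol\psi)\,U^3+2\la DU,(\Pi-1)U^2\ra .
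\end{align*}
The last term is $O(R\epsilon^{1/2})$, because $\|(\Pi-1)U^2\|_{L^2}\lesssim\epsilon^{1/2}\|U^2\|_{L^1_xL^2_\by}$. The other terms are bounded uniformly in $R\ge1$ and $\epsilon$. As $\epsilon\to0$ and then $R\to\infty$, their sum tends to $-2B+\frac23K$, uniformly on the $x$-translates of a compact set. Since $U$ is confined and $\mathcal V'$ has time average zero, $-2B+\frac23K$ has time average zero. But
$$J=-6E+2B-\tfrac23K .$$
So $J$ has time average $-6E$, and $E\ge0$ because $U$ is stalled.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(3)]
Let $\hat\phi\in C_c^\infty$ be supported where the Hessian of $\xi_1|\bxi|^2$ is invertible. Such $\phi$ are dense in $L^2$. By stationary phase,
$$\big|\partial_t\la u,e^{-t\partial_x\Delta}\phi\ra\big|=\big|\la u^2,\partial_xe^{-t\partial_x\Delta}\phi\ra\big|\lesssim t^{-3/2}M(u_0).$$
So $u_+$ exists. For the same reason, $e^{-t\partial_x\Delta}u_+$ tends weakly to $0$ after arbitrary translations. The functions $e^{-t\partial_x\Delta}u_+$ and $Q_{c_j}(\cdot-\ba_j(t))$ are thus asymptotically orthogonal, and Bessel's inequality gives $M_\infty\ge0$.

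Let $U$ be a stalled limit profile, obtained along $(t_n,x_n,\by_n)$. It is not a solitary wave, so its centers diverge from every $\ba_j(t_n)$. Bessel's inequality now gives $M(U)\le M_\infty$. By Lemma \ref{L:stalled}, $\beta_*\le\frac49\bar c(M_\infty)$.

Suppose that $u_0$ has the rotation symmetry, with $k\ge2$. If $\by_n$ is unbounded, the $k$ rotated copies of the profile are asymptotically orthogonal along a subsequence. Then $M(U)\le M_\infty/k$, and Lemma \ref{L:stalled} gives the stated bound. If $\by_n$ is bounded, we may take $\by_n=0$, and $U$ has the same symmetry. A ball containing more than half of the mass of $U(t)$ must then meet its rotated image, so it lies within a bounded distance of the axis. Hence $U$ is confined, and $E(U)\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:large}]
By hypothesis and item (3) of Theorem \ref{T:main}, $\beta_*\le\frac49\bar c<-6E/M$. Item (4) then shows that $c=c_1$ exists and that $c\ge-6E/M$. Since $M_\infty\ge0$, we have $c\le\bar c$. The mass $M-M(Q_c)$ is that of a solitary wave of speed $(\sqrt{\bar c}-\sqrt c)^2$. By item (3), this number bounds both $\beta_*$ and all the speeds $c_j$ with $j\ge2$. The corollary follows from item (2), applied with a speed $\beta<c$ just above this number.
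\end{proof}

\end{document}
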